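\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\epsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Master theorems for intervals, sectors and polygons]{P\'olya--Schur Master Theorems for Intervals, Sectors and Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the linear operators, in bounded or unbounded degree, that preserve polynomials with all zeros in a closed half-line, interval, sector, double sector or convex polygon. This settles the remaining cases on a list of Borcea and Br\"and\'en. For the half-line it suffices to test the polynomials $z^j(z-w)^k$, and no smaller closed family will do. More generally, a bounded number of distinct zeros suffices in the test polynomials for every Boolean combination of circular domains, but not for every smooth convex set.
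\end{abstract}

\maketitle

\section{Introduction}

For $\Om\subseteq\CC$ let $\pi(\Om)$ be the set of non-zero complex polynomials with no zeros outside $\Om$, and put $\pi^0(\Om)=\pi(\Om)\cup\{0\}$. We write $\pi_n(\Om)$ and $\pi_n^=(\Om)$ for the elements of $\pi(\Om)$ of degree at most $n$ and exactly $n$, and $\CC_n[z]$, $\RR_n[z]$ for the spaces of polynomials of degree at most $n$. The theory begun by Laguerre and by P\'olya and Schur \cite{PS} centres on two questions.

\begin{problem}\label{p1}
Which linear operators map $\pi(\Om)$ into $\pi^0(\Om)$?
\end{problem}

\begin{problem}\label{p2}
Which linear operators map $\pi_n(\Om)$, or $\pi_n^=(\Om)$, into $\pi^0(\Om)$?
\end{problem}

An answer for $\pi_n^=(\Om)$ and all $n$ answers the other versions too. Borcea and Br\"and\'en \cite{BB} solved both problems for closed circular domains (disks, half-planes, complements of disks) and their boundaries. In \cite[\S4]{BB} they asked for the cases of open circular domains, strips, sectors and double sectors, half-lines, and intervals. Melamud \cite{M} treated the first of these and Br\"and\'en and Chasse \cite{BC} the second. Here we solve Problems~\ref{p1}--\ref{p2} when $\Om$ is closed and is
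\begin{itemize}
\item[(i)] a half-line,
\item[(ii)] an interval,
\item[(iii)] a sector,
\item[(iv)] a double sector,
\item[(v)] a convex polygon.
\end{itemize}

Cases (i)--(ii) were posed again in \cite[Problem 2]{Br}, and the interval is recorded as open in \cite{ABS}. The closest earlier result is due to Leake \cite{L}, who described the interval preservers among those operators that also preserve real-rootedness. We need no such hypothesis. Cases (iii)--(iv) are listed as open in \cite{BC}.

The answer in \cite{BB} rests on the Grace--Walsh--Szeg\H{o} theorem, which is special to circular domains. A partial substitute is the principle that extreme points of linear slices have few distinct zeros. It goes back to Hoeffding \cite{H}, and was developed for the line by Riener and Schabert \cite{RS} and for half-planes by Debus, Riener and Schabert \cite{DRS}. Lemma~\ref{extreme} below is their argument, and Theorems~\ref{second} and~\ref{boolean} follow from it quickly. Our sharp results require new coincidence theorems (Theorems~\ref{coinP} and~\ref{coinS}). We combine these with a continuity argument in the spirit of the edge theorem of control theory \cite{BHH}.

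Cases (i)--(ii) are stated in \S\ref{s21} and cases (iii)--(iv) in \S\ref{s22}. In \S\ref{s23} we treat (v) and ask for which sets criteria of this type can exist. The proofs occupy \S\ref{s3}, and \S\ref{s4} lists what remains open.

\section{Main Results}

\begin{notation}
We write $\Om'=\CC\setminus\Om$ and
\[
G_\theta=\{z\ne0:|\arg z|<\theta\},\quad S_\theta=\{z\neq0:|\arg z|\le\theta\},\quad \Si_\theta=S_\theta\cup\{0\},
\]
so that $\Si_0=[0,\infty)$. Operators are linear and act on the variable $z$. Exponents are non-negative integers. An operator is \emph{real} if it maps real polynomials to real polynomials. It is \emph{$\Om$-trivial} if $T(f)=\alpha(f)P$ with $\alpha$ a linear functional and $P\in\pi(\Om)$. A polynomial is \emph{weakly stable} on a set if it has no zero there or is identically zero.
\end{notation}

\subsection{Half-Line and Interval Preservers}\label{s21}

\begin{theorem}\label{edge}
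Let $T:\RR_n[z]\to\RR[z]$ and let $\La$ be a closed proper subset of $\RR$.
\begin{itemize}
\item[(a)] $T$ maps $\pi_n([0,\infty))$ into $\pi^0(\La)$ if and only if
\[
T[z^j(z-w)^k]\in\pi^0(\La)\qquad\text{for all } w\ge0,\ j+k\le n.
\]
\item[(b)] For $a<b$, $T$ maps $\pi_n^=([a,b])$ into $\pi^0(\La)$ if and only if
\[
T[(z-a)^i(z-b)^j(z-w)^k]\in\pi^0(\La)\qquad\text{for all } w\in[a,b],\ i+j+k=n.
\]
\end{itemize}
\end{theorem}

The ordered zeros of the polynomials in $\pi_n^=([a,b])$ fill a simplex, and the test polynomials are its edges.

\begin{corollary}[Algebraic Characterization: Half-Line and Interval Case]
An operator $T:\RR[z]\to\RR[z]$ maps $\pi([0,\infty))$ into $\pi^0([0,\infty))$ if and only if it does so on all $z^j(z-w)^k$ with $w\ge0$. It maps $\pi([a,b])$ into $\pi^0([a,b])$ if and only if it does so on all $(z-a)^i(z-b)^j(z-w)^k$ with $w\in[a,b]$.
\end{corollary}

\begin{remark}
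Complex operators give nothing new. If $T$ is a complex preserver and $s,t\in\RR$, then $\operatorname{Im}\big(Tf(s)\overline{Tf(t)}\big)$ vanishes for $f$ in an open subset of $\RR_n[z]$, hence for all $f\in\RR_n[z]$. So each such $Tf$ is a multiple of a real polynomial. If $P,Q$ are real and linearly independent, $P+\eta Q$ has this property only for real $\eta$. Thus $T$ is $\La$-trivial or a constant multiple of a real operator.
\end{remark}

\begin{remark}\label{charlier}
Let $T(z^m)=z(z-1)\cdots(z-m+1)$. For $w>0$, $T[z^j(z-w)^k]$ is $T(z^j)$ times a Charlier polynomial in $z-j$. We recover the known fact that $T$ preserves $\pi([0,\infty))$, cf.~\cite{Bre}. This operator is not covered by \cite{L}, since $T[(z+1)^2]=z^2+z+1$. Unlike the transcendental symbols in \cite{BB}, its symbol $T[e^{zw}]=(1+w)^z$ is not entire.
\end{remark}

The test family is the smallest possible closed one.

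\begin{theorem}\label{optimal}
Let $g=z^j(z-w)^k$ with $w>0$, $k\ge1$, $j+k\le n$, and let $\mathcal N$ be a neighbourhood of $g$ in the projective space of $\CC_n[z]$. There is a real operator $T$ that maps $\pi_n([0,\infty))\setminus\mathcal N$ into $\pi([0,\infty))$, while $T(g)$ has non-real zeros.
\end{theorem}

Borcea and Br\"and\'en also asked for the operators that generalize multiplier sequences of the second kind. This is the case $\La=\RR$ of the next statement.

\begin{theorem}\label{second}
Let $\La\subseteq\CC$ be arbitrary. Then $T:\CC_n[z]\to\CC[z]$ maps $\pi_n([0,\infty))$ into $\pi^0(\La)$ if and only if it does so on all $z^j(z-u)^k(z-w)^l$ with $u,w\ge0$ and $j+k+l\le n$.
\end{theorem}

Two parameters are needed for $\La=\RR$. Indeed, for $n=2$ and small $\eps>0$, the polynomial $T(f)=f(1)(z^2-1)+f(2)z+\eps f''(0)(z^2+1)$ has positive discriminant whenever $f=z^j(z-w)^k$, but not for $f=(z-1)(z-2)$.

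\subsection{Sector and Double Sector Preservers}\label{s22}

\begin{theorem}\label{sector}
Let $0<\theta<\pi/2$, $n\ge1$ and $T:\CC_n[z]\to\CC[z]$. Then $T$ maps $\pi_n(\Si_\theta)$ into $\pi^0(\Si_\theta)$ if and only if either
\begin{itemize}
\item[(a)] $T$ is $\Si_\theta$-trivial, or
\item[(b)] $T[z^j(z-u)(z-w)^k]$ is weakly stable on $\Si_\theta'\times G_\theta\times G_\theta$, as a polynomial in $(z,u,w)$, whenever $j+k<n$.
\end{itemize}
If $T$ is real or if $\theta\ge\pi/4$, then \textup{(b)} may be replaced by
\begin{itemize}
\item[(c)] $T[z^j(z-w)^k]$ is weakly stable on $\Si_\theta'\times G_\theta$ whenever $j+k\le n$.
\end{itemize}
For every $\theta<\pi/4$ there is a complex operator on $\CC_2[z]$ that satisfies \textup{(c)} and is not a preserver.
\end{theorem}

So the bivariate symbols decide the problem for all complex operators exactly when the opening $2\theta$ is at least a right angle. Applying the theorem for all large $n$ gives the following.

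\begin{corollary}[Algebraic Characterization: Convex Sector Case]
Let $0<\theta<\pi/2$. An operator $T:\CC[z]\to\CC[z]$ maps $\pi(\Si_\theta)$ into $\pi^0(\Si_\theta)$ if and only if it is $\Si_\theta$-trivial or \textup{(b)} holds for all $j,k$. If $T$ is real or $\theta\ge\pi/4$, one may use \textup{(c)} instead.
\end{corollary}

For the non-convex cases put $H_k(z,u,w)=T[(z-u)^k(z-w)^{n-k}]$, $0\le k\le n$.

\begin{theorem}\label{double}
Let $n\ge1$ and $T:\CC_n[z]\to\CC[z]$.

\textup{(1)} Let $\Om=\Si_\theta$ with $\pi/2\le\theta<\pi$. Then $T$ maps $\pi_n(\Om)$ into $\pi^0(\Om)$ if and only if it is $\Om$-trivial or no $H_k$ has a zero in $\Om'\times G_\theta\times G_\theta$.

\textup{(2)} Let $\Om=\Si_\theta\cup(-\Si_\theta)$ with $0<\theta<\pi/2$. Then $T$ maps $\pi_n(\Om)$ into $\pi^0(\Om)$ if and only if either
\begin{itemize}
\item[(a)] $T$ is $\Om$-trivial, or
\item[(b)] $T(z^k)=0$ for $0<k<n$, and $T(z^n\pm w^n)\in\pi^0(\Om)$ for all $w\in\Si_\theta$, or
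\item[(c)] for each component $U$ of $\Om'$ there is a component $W$ of $\Om'$ such that no $H_k$ has a zero with $z\in U$ and $u,w\notin\overline W$.
\end{itemize}
\end{theorem}

\subsection{Polygons and More General Sets}\label{s23}

\begin{theorem}\label{polygon}
Let $\Om$ be a compact convex polygon with vertices $v_1,\dots,v_s$, whose interior $G$ contains $0$, and let $n\ge1$. Then $T:\CC_n[z]\to\CC[z]$ maps $\pi_n^=(\Om)$ into $\pi^0(\Om)$ if and only if it is $\Om$-trivial or
\[
T\Big[(z-u)(z-w)^k\prod_{i=1}^s(z-tv_i)^{m_i}\Big]\ne0
\]
whenever $z\in\Om'$, $u,w\in G$, $0<t<1$ and $k+\sum m_i=n-1$.
\end{theorem}

All these criteria, like those of \cite{BB,BC}, involve a number of parameters that does not grow with the degree. This holds for a large class of sets, closed or not.

\begin{theorem}\label{boolean}
Let $\Om\subseteq\CC$ be obtained from $s$ open or closed circular domains by unions, intersections and complements, and let $\La\subseteq\CC$ be arbitrary. An operator maps $\pi^=_n(\Om)$ into $\pi^0(\La)$ if and only if it does so on the elements with at most $4(s+1)^2$ distinct zeros.
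\end{theorem}

One might hope for such a bound for every closed convex set. This is false.

\begin{theorem}\label{smooth}
There is a compact convex set $\Om$ with $C^\infty$ boundary and the following property. For every $N$, some $T:\CC[z]\to\CC[z]$ maps all elements of $\pi(\Om)$ with at most $N$ distinct zeros into $\pi^0(\Om)$, but does not map $\pi(\Om)$ into $\pi^0(\Om)$.
\end{theorem}

\section{Proofs of the Main Results}\label{s3}

\subsection{Kernels and Extreme Points}

Let $e_k$ be the elementary symmetric polynomials. For $T:\CC_n[z]\to\CC[z]$ put
\begin{equation}\label{FT}
F_T(z;x)=T\Big[\prod_{i=1}^n(z-x_i)\Big]=\sum_{k=0}^nc_k(z)e_k(x),\qquad c_k=(-1)^kT(z^{n-k}).
\end{equation}
We use Hurwitz' theorem in the following form: a locally uniform limit of polynomials that are weakly stable on an open set is, if it is a polynomial, weakly stable there. In particular, for closed unbounded $\Om$ the two versions of Problem~\ref{p2} coincide. The first lemma is essentially \cite[Lemmas 1--2]{BB}.

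\begin{lemma}\label{kernel}
Let $\Om\ne\CC$ be the closure of its non-empty interior $G$. Then $T$ maps $\pi_n^=(\Om)$ into $\pi^0(\Om)$ if and only if it is $\Om$-trivial or $F_T$ has no zero in $\Om'\times G^n$.
\end{lemma}

\begin{proof}
Sufficiency follows from Hurwitz' theorem. If $T$ is a preserver and $F_T$ has such a zero, then $T(f)=0$ for some $f\in\pi_n^=(G)$. For any $g\in\CC_n[z]$ and small $\eps$ we get $T(g)=\eps^{-1}T(f+\eps g)\in\pi^0(\Om)$. A two-dimensional space contains a non-zero polynomial vanishing at any given point of $\Om'$, so $T$ has rank at most one.
\end{proof}

\begin{lemma}\label{extreme}
Let $K\subset\CC$ be compact, let $\ell:\CC_n[z]\to\CC$ be linear, and let $M$ be the set of monic polynomials in $\pi_n^=(K)\cap\ker\ell$. Then $M$ lies in the convex hull of its elements having
\begin{itemize}
\item[(a)] at most $d$ distinct zeros in $(a,b)$, if $K=[a,b]$, where $d=1$ for real $\ell$ and $d=2$ in general;
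\item[(b)] at most $(m+1)^2$ distinct zeros, if $K$ is a Boolean combination of circular domains bounded by $m$ circles or lines.
\end{itemize}
\end{lemma}

\begin{proof}
Since $M$ is compact, it suffices to bound the number of zeros of an extreme point $f\in M$ of its convex hull. If the bound fails, we write $f=gh$ with $h$ monic and square-free, and find $q\neq0$ such that $g(h\pm\eps q)\in M$ for small $\eps$. This contradicts extremality.

In (a) let $h$ have $d+1$ zeros, all in $(a,b)$, and take $0\ne q\in\RR_d[z]$ with $\ell(gq)=0$.

In (b), if $f$ has two distinct zeros lying on none of the circles, let these be the zeros of $h$ and take $0\ne q\in\CC_1[z]$ with $\ell(gq)=0$. If $f$ has four distinct zeros lying on a circle $C$ and on no other, let these be the zeros of $h$. Transporting $\RR_4[z]$ by a M\"obius map gives a real five-dimensional space $E\ni h$ whose elements near $h$ have all their zeros on $C$. The conditions $\deg q\le3$ and $\ell(gq)=0$ are four real linear equations, so they have a solution $0\ne q\in E$. Finally, at most $m(m-1)$ points lie on two circles, and $1+3m+m(m-1)=(m+1)^2$.
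\end{proof}

The real linear bijection
\begin{equation}\label{transfer}
f\longmapsto(b-z)^nf\Big(\frac{z-a}{b-z}\Big)
\end{equation}
takes $\pi_n([0,\infty))$ onto $\pi_n^=([a,b])$. Hence by (a), every element of $\pi_n([0,\infty))\cap\ker\ell$ is a linear combination of elements of that set with at most $d$ distinct positive zeros.

\begin{proof}[Proof of Theorems~\ref{second} and~\ref{boolean}]
Only sufficiency needs proof. Let $f$ belong to the class in question and suppose that $Tf(\zeta)=0$ with $\zeta\notin\La$. Put $\ell(g)=Tg(\zeta)$. Every test polynomial in $\ker\ell$ lies in $\ker T$. So $T(f)=0$ as soon as $f$ is a linear combination of test polynomials in $\ker\ell$. For Theorem~\ref{second} this has just been shown.

For Theorem~\ref{boolean}, write $\Om$ as a union of intersections of the $s$ domains and their complements. Replace each open one among these $2s$ sets by a slightly smaller closed circular domain, and intersect with a large closed disk. This gives a compact $K\subseteq\Om$ containing the zeros of $f$. Lemma~\ref{extreme}(b) applies with $m\le2s+1$.
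\end{proof}

\subsection{A Coincidence Theorem for Polygons}

Here circles and circular domains are taken on the Riemann sphere.

\begin{definition}
A \emph{circular polygon} is a connected intersection $K=D_1\cap\dots\cap D_s$ of closed circular domains such that each circle $\partial D_i$ contains a vertex. A \emph{vertex} is a point of $K$ lying on two distinct circles $\partial D_i\ne\partial D_j$.
\end{definition}

Compact convex polygons are examples. So is $K_\theta=\Si_\theta\cup\{\infty\}$ for $0\le\theta<\pi/2$, with vertices $0$ and $\infty$; here $K_0$ is the intersection of the upper, lower and right half-planes. For $B(x,y)=\alpha+\beta(x+y)+\gamma xy$ we set $B(\infty,y)=B(y,\infty)=\beta+\gamma y$ and $B(\infty,\infty)=\gamma$.

The next lemma says that zeros off the diagonal survive perturbation.

\begin{lemma}\label{persist}
Let $K$ be a circular polygon with vertex set $V$. Suppose that $B$ has no zero in $V\times K$, and that $B(x,y)=0$ for two distinct points $x,y\in K\cap\CC$. Let $\mathcal N$ be a neighbourhood of $(x,y)$. Then every $\tilde B$ of the same form sufficiently close to $B$ has a zero in $\mathcal N\cap K^2$. If $K=K_\theta$, it has a zero in $\mathcal N\cap K_{\tilde\theta}^2$ whenever $(\tilde B,\tilde\theta)$ is sufficiently close to $(B,\theta)$ and $\tilde\theta\ge0$.
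\end{lemma}

\begin{proof}
If $\alpha\gamma=\beta^2$, then $B(s,t)=\lambda(s)\lambda(t)$ for an affine $\lambda$ vanishing at $x$ or $y$, and $B$ has a zero in $V\times K$. So $\alpha\gamma\neq\beta^2$, and the zero set of $B$ is the graph of the M\"obius involution $\sigma(s)=-(\alpha+\beta s)/(\beta+\gamma s)$, which exchanges $x$ and $y$. As $\sigma$ depends continuously on $B$, the conclusions hold in each of the following situations.
\begin{itemize}
\item[(A)] There are points $s$ arbitrarily close to $x$ such that one of $s,\sigma(s)$ lies in $K$ and the other in the interior of $K$.
\item[(B)] A boundary arc of $K$ and a boundary arc of $\sigma(K)$ cross transversally at $x$.
\end{itemize}
Suppose that neither occurs. Then $x$ and $y$ are not interior points, and by hypothesis they are not vertices. So they lie on unique defining circles $C_x$ and $C_y$. Let $D_x$ be the intersection of the $D_i$ bounded by $C_x$, which is a circular domain or $C_x$ itself. It contains $K$ and coincides with $K$ near $x$. Define $D_y$ likewise.

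Since (B) fails, $C_x$ and $\sigma(C_y)$ have the same tangent at $x$. Let $L$ be the circle through $x$ and $y$ with this tangent at $x$. Either $L=C_x$, or $L\setminus\{x\}$ lies strictly on one side of $C_x$. In the second case it lies in the interior of $D_x$, because $y\in D_x$. We also have $y=\sigma(x)\in\sigma(D_y)$. So either $L=\sigma(C_y)$, or $L\setminus\{x\}$ lies in the interior of $\sigma(D_y)$. Since (A) fails, $C_x=L=\sigma(C_y)$.

Now $\{s\in C_x: s\in K,\ \sigma(s)\in K\}$ is closed and non-empty. For $s$ in this set neither $s$ nor $\sigma(s)$ is a vertex, so the set is also open in $C_x$. It is therefore all of $C_x$. But $C_x$ contains a vertex, a contradiction.
\end{proof}

\begin{theorem}\label{coinP}
Let $K\subset\CC$ be a circular polygon. If a symmetric multi-affine polynomial $F$ has a zero in $K^n$, then it has one of the form $(u,w,\dots,w,v_1,\dots,v_r)$, where $u,w\in K$, $0\le r<n$ and the $v_i$ are vertices.
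\end{theorem}

\begin{proof}
We use induction on $n$, the case $n\le2$ being trivial. If some zero in $K^n$ has a vertex as a coordinate, fix that coordinate and apply the induction hypothesis. Otherwise the set $W$ of first coordinates of zeros in $K^n$ is a non-empty closed proper subset of the connected set $K$. Choose a zero $x\in K^n$ such that $x_1$ is not interior to $W$ relative to $K$. If two of $x_2,\dots,x_n$ were distinct, Lemma~\ref{persist} applied to those two variables would put all points of $K$ near $x_1$ in $W$. Hence $x_2=\dots=x_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{polygon}]
The set $G$ is the increasing union of the polygons $t\Om$, $0<t<1$. Combine Lemma~\ref{kernel} with Theorem~\ref{coinP} for $F_T(z;\cdot)$ and $K=t\Om$.
\end{proof}

\subsection{Coincidence Theorems for Sectors}

For sectors we can keep the vertices fixed, even if $F$ vanishes there. Given $c=(c_0,\dots,c_n)\in\CC^{n+1}$ and $0\le i\le j\le n$, put
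\[
F_{ij}(x_1,\dots,x_{j-i})=\sum_{k=0}^{j-i}c_{i+k}e_k(x),\qquad J_{ij}(w)=F_{ij}(w,\dots,w),\qquad F=F_{0n}.
\]
If $c$ comes from an operator as in \eqref{FT}, then
\begin{equation}\label{faces}
F_{ij}=(-1)^i\,T\big[z^{n-j}(z-x_1)\cdots(z-x_{j-i})\big].
\end{equation}
The \emph{support} of $c$ is $\{k:c_k\ne0\}$. If $i<j$ are consecutive elements of the support, then $J_{ij}=c_i+c_jw^{j-i}$. Weak stability on $S\subseteq\CC$ will mean weak stability on the appropriate power of $S$. Throughout this subsection $0\le\theta<\pi/2$.

\begin{lemma}\label{ratios}
Let $x\in S_\theta^n$ and $1\le k\le n$. Then $e_k(x)\ne0$ and $r_k:=e_k/e_{k-1}$ takes its value in $S_\theta$. Moreover $|r_k(x)|\asymp m_k(x)$, the $k$th largest of the $|x_i|$, with constants depending only on $n$ and $\theta$. Consequently, for $i<j$ we have $e_j(x)/e_i(x)=w^{j-i}$ for some $w\in S_\theta$.
\end{lemma}

\begin{proof}
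The set $S_\theta$ is closed under sums, inverses and geometric means, and $|\sum y_i|\ge\cos\theta\sum|y_i|$ for $y_i\in S_\theta$. This settles $k=1$. Let $\hat x_i$ be $x$ with $x_i$ omitted. For $k\ge2$, the relations $ke_k(x)=\sum_ix_ie_{k-1}(\hat x_i)$ and $e_{k-1}(x)=e_{k-1}(\hat x_i)+x_ie_{k-2}(\hat x_i)$ give the identity (cf.~\cite{ML})
\[
k\,r_k(x)=\sum_{i=1}^n\Big(\frac1{x_i}+\frac1{r_{k-1}(\hat x_i)}\Big)^{-1}.
\]
By induction $r_k(x)\in S_\theta$ and $|r_k(x)|\asymp\max_i\min(|x_i|,m_{k-1}(\hat x_i))=m_k(x)$.
\end{proof}

\begin{lemma}\label{main}
Let $c$ and $\theta$ depend continuously on a point $\tau$ of a connected metric space $X$. Assume that the support of $c$ is independent of $\tau$ and has at least three elements. Assume also that, for every $\tau$, the polynomial $J_{0n}$ and all $F_{ij}$ with $j-i<n$ are weakly stable on $S_\theta$. Put
\[
Z=\{(\tau,x):x\in S_{\theta(\tau)}^n,\ F(x)=0\}.
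\]
Then every non-empty, relatively open and closed $Z_0\subseteq Z$ contains, for each $\tau\in X$, a point of the form $(\tau,(u,w,\dots,w))$.
\end{lemma}

\begin{proof}
\emph{Step 1: zeros do not escape.} Let $(\tau_\nu,x^\nu)\in Z$ and $\tau_\nu\to\tau$. We claim that a subsequence converges in $Z$. If not, we may assume that $p$ coordinates of $x^\nu$ tend to $\infty$, that $n-q$ tend to $0$, and that the remaining $q-p<n$ tend to a point $y\in S_{\theta(\tau)}^{q-p}$. Divide $F(x^\nu)=0$ by the product of the $p$ large coordinates. In the limit we get $F_{pq}(y)=0$ at $\tau$, so $c_p=\dots=c_q=0$.

Let $i<p$ and $j>q$ be the nearest elements of the support. By Lemma~\ref{ratios}, $r_k(x^\nu)\to\infty$ for $k\le p$ and $r_k(x^\nu)\to0$ for $k>q$. Hence
\[
0=F(x^\nu)=\big(c_i(\tau)+o(1)\big)e_i(x^\nu)+\big(c_j(\tau)+o(1)\big)e_j(x^\nu).
\]
If only one of $i,j$ exists, then only one term is present, which is absurd. Otherwise $e_j(x^\nu)/e_i(x^\nu)\to-c_i(\tau)/c_j(\tau)$. By Lemma~\ref{ratios} this limit equals $w^{j-i}$ for some $w\in S_{\theta(\tau)}$. Then $J_{ij}(w)=0$ although $J_{ij}\not\equiv0$, contrary to the hypotheses.

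\emph{Step 2: zeros persist.} Fix $\tau$ and $x_3,\dots,x_n\in S_\theta$, and write
\begin{equation}\label{abc}
F=B(x_1,x_2)=\alpha+\beta(x_1+x_2)+\gamma x_1x_2.
\end{equation}
For $y\in S_\theta$, the numbers $\alpha$, $\beta$, $\gamma$, $\alpha+\beta y$, $\beta+\gamma y$ are values of $F_{0,n-2}$, $F_{1,n-1}$, $F_{2,n}$, $F_{0,n-1}$, $F_{1,n}$, respectively. Each of these polynomials omits at most two of the $c_k$, so none is identically zero. The five numbers are therefore non-zero, that is, $B$ has no zero in $\{0,\infty\}\times K_\theta$. By symmetry, Lemma~\ref{persist} applies to any two distinct coordinates of a point of $Z$. Two such coordinates always exist, since $J_{0n}$ has no zero in $S_\theta$.

\emph{Step 3.} The projection of $Z_0$ to $X$ is closed by Step 1 and open by Step 2, so it is all of $X$. By Step 1 each fibre is compact. Choose a point of the fibre with $|x_1|$ maximal. If two of $x_2,\dots,x_n$ were distinct, Lemma~\ref{persist} would give a nearby point of the fibre with first coordinate $(1+\eps)x_1$. Hence $x_2=\dots=x_n$.
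\end{proof}

\begin{theorem}\label{coinS}
\begin{itemize}
\item[(i)] Let $c$ and $\theta$ depend continuously on a point $\tau$ of a connected metric space, with the support of $c$ constant. Suppose that all $J_{ij}$ are weakly stable on $S_\theta$ for every $\tau$. If all $F_{ij}$ are weakly stable on $S_\theta$ for one $\tau$, then they are so for every $\tau$.
\item[(ii)] If all $F_{ij}(u,w,\dots,w)$, $i<j$, are weakly stable on $S_\theta$, then so are all $F_{ij}$.
\item[(iii)] If all $J_{ij}$ are weakly stable on $G_{\pi/4}$, then so are all $F_{ij}$.
\end{itemize}
\end{theorem}

\begin{proof}
In each part all $J_{ij}$ are weakly stable, and the hypothesis passes to the subsequences $(c_i,\dots,c_j)$. By induction on $n$ we may assume the conclusion for $j-i<n$, so only $F$ is at issue. If the support has at most two elements, Lemma~\ref{ratios} gives the conclusion. So assume that it has at least three. Then (i) and (ii) follow from Lemma~\ref{main} with $Z_0=Z$.

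To prove (iii), put $G=G_{\pi/4}$. By (i), with $c$ fixed and $\theta\in[0,\pi/4)$, it suffices to show that $F$ has no zero in $(0,\infty)^n$. Suppose that it has one.

Let $x_2,\dots,x_n\in G$ and use \eqref{abc}. By Step 2 above, $\alpha\beta\gamma\neq0$ and $-\alpha/\beta,-\beta/\gamma\notin G$. Thus $|\arg(\beta/\alpha)|$ and $|\arg(\gamma/\beta)|$ are at most $3\pi/4$, and neither
\[
P=x_2\gamma/\beta\qquad\text{nor}\qquad Q=\alpha/(x_2\beta)
\]
is a negative real number. With principal arguments, the function
\[
\Psi(x_2,\dots,x_n)=\arg(1+P)+\arg(1+\overline Q)\in(-2\pi,2\pi)
\]
is therefore continuous on $G^{n-1}$. If $\arg x_2=-\pi/4+\delta$, then
\begin{equation}\label{bound}
\arg P,\ \ \arg\overline Q,\ \ \arg(1+P),\ \ \arg(1+\overline Q)\ \le\ \pi/2+\delta.
\end{equation}

Apply Lemma~\ref{main} with $X=(-\pi/4,\pi/4)$, $c_k(\tau)=e^{ik\tau}c_k$ and $\theta=0$. We may identify $Z$ with the set of zeros of $F$ in $G^n$ whose coordinates have a common argument $\tau$. The equation $F=0$ reads $(1+P)/(1+Q)=-x_2/x_1$, so $\Psi=\pm\pi$ on $Z$. Conjugating $c$ if necessary, we may assume that $Z_0=\{\Psi=\pi\}$ is non-empty. The lemma then gives $w_\nu\in G$ with $\arg w_\nu\to-\pi/4$ and $\Psi(w_\nu,\dots,w_\nu)=\pi$. We may assume that $w_\nu\to w^*\in\CC\cup\{\infty\}$.

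From now on let $x_2=\dots=x_n=w$. By \eqref{bound}, both terms of $\Psi$ tend to $\pi/2$ along $w_\nu$. A finite limit point of $P$ or $\overline Q$ would lie in the closed first quadrant, where $\arg(1+\cdot)<\pi/2$. Hence $P,Q\to\infty$. Consider the rational function
\[
h(w)=\frac{1+P}{1+Q}=\frac{wJ_{1,n}(w)}{J_{0,n-1}(w)}.
\]
Since $J_{1,n}'=(n-1)\gamma$ and $J_{0,n-1}'=(n-1)\beta$, we have
\[
\frac{wh'(w)}{h(w)}=1+(n-1)\Big(\frac P{1+P}-\frac1{1+Q}\Big),
\]
and this takes the value $n$ at $w^*$.

If $w^*=0$ or $w^*=\infty$, then $h$ has a zero, respectively a pole, of order $n$ there. This forces $c_1=\dots=c_{n-1}=0$, contrary to our assumption on the support. Otherwise $h$ is finite and non-zero at $w^*$. As $\Psi$ is a continuous branch of $\arg h$ on $G$, its value at $w=w^*e^{i\delta}$ is $\pi+n\delta+o(\delta)$ as $\delta\downarrow0$. By \eqref{bound}, $n=2$. But then $PQ=c_0c_2/c_1^2$ is constant, which contradicts $P,Q\to\infty$.
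\end{proof}

\subsection{Half-Lines, Intervals and Sectors}

\begin{proof}[Proof of Theorem~\ref{edge}]
By \eqref{transfer} it suffices to prove (a), where necessity is clear. Assume that $T$ passes the tests. The set $\La'$ is connected, and the support of $c(\zeta)$ in \eqref{FT} is the same for all $\zeta\in\La'$, because $T(z^j)\in\pi^0(\La)$. Fix a real $\zeta_0\in\La'$ and put $\ell(f)=Tf(\zeta_0)$.

Suppose first that the $c_k(\zeta_0)$ take both signs. Each $c_k(\zeta_0)$ is a limit of values of $F_T(\zeta_0;x)/(x_1\cdots x_k)$ on the connected set $x_1>\dots>x_n>0$. So $\ell$ vanishes at a polynomial with $n$ simple positive zeros. All nearby real polynomials lie in $\pi_n([0,\infty))$, so the hyperplane $\ker\ell$ is spanned by its elements in $\pi_n([0,\infty))$. By Lemma~\ref{extreme}(a) with $d=1$, it is spanned by the test polynomials it contains. These lie in $\ker T$. Thus $T$ has rank one, its range is spanned by some $T(z^j)\in\pi(\La)$, and we are done.

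Otherwise the non-zero $c_k(\zeta_0)$ have one sign, so at $\zeta_0$ all $F_{ij}$ are weakly stable on $S_0=(0,\infty)$. Suppose that $J_{ij}(w)=0$ at some $\zeta\in\La'$, with $w>0$. By \eqref{faces} and the hypothesis, $T[z^{n-j}(z-w)^{j-i}]=0$. Evaluating at $\zeta_0$ shows that none of $i,\dots,j$ is in the support. Hence all $J_{ij}$ are weakly stable on $S_0$ for every $\zeta\in\La'$.

By Theorem~\ref{coinS}(i), with $\tau=\zeta$ and $\theta=0$, either $T=0$ or $F_T$ has no zero in $\La'\times(0,\infty)^n$. Hurwitz' theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sector}]
Let $T$ be a preserver that is not $\Si_\theta$-trivial. By Lemma~\ref{kernel}, $F_T$ has no zero in $\Si_\theta'\times G_\theta^n$. Let some variables tend to $0$ and others, after dividing by them, to $\infty$. Hurwitz' theorem shows that all polynomials \eqref{faces} are weakly stable for $z\in\Si_\theta'$ and $x_l\in G_\theta$. This gives (b) and (c).

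Conversely, let $T\ne0$ satisfy (b) or (c). Then $T[(z-w)^n]$ has no zero in $\Si_\theta'\times G_\theta$, so $c(\zeta)\ne0$ for $\zeta\in\Si_\theta'$. By Lemma~\ref{kernel} it suffices to show that $F_T(\zeta;\cdot)$ is weakly stable on $S_\eta$ for all $(\zeta,\eta)\in X=\Si_\theta'\times[0,\theta)$. Under (b) this is Theorem~\ref{coinS}(ii).

Under (c) the support of $c(\zeta)$ is constant, by the case $k=0$. So by Theorem~\ref{coinS}(i) we need only check that all $F_{ij}$ are weakly stable on $S_0$ at $\zeta=-1$. If $\theta\ge\pi/4$, this follows from Theorem~\ref{coinS}(iii). If $T$ is real, note that $c_i+c_jw^{j-i}$ has no positive zero for consecutive elements $i<j$ of the support. So the non-zero $c_k(-1)$ have one sign, which suffices.

Finally let $\theta<\pi/4$. Define $\ell$ on $\CC_2[z]$ by
\[
\ell\big((z-x)(z-y)\big)=e^{-3\pi i/4}+r(x+y)+e^{3\pi i/4}xy,\qquad r>0.
\]
For these coefficients the zeros of $J_{01}$ and $J_{12}$ have argument $\pi/4$, and those of $J_{02}$ tend to $\pm e^{-\pi i/4}$ as $r\to0$. So for small $r$, $\ell$ does not vanish on the projectively compact family $z^j(z-w)^k$, $w\in\Si_\theta$, $j+k\le2$. For small $\eps>0$ the operator
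\[
T(f)=\ell(f)(z-1)+\eps f(0)(z+1)
\]
maps this family to linear polynomials with zero near $1$, so (c) holds. However, if $x>0$ and $r(x+1/x)=\sqrt2$, then $T[(z-x)(z-1/x)]=\eps(z+1)$.
\end{proof}

The connectivity argument in part (2) below adapts one used for strips in \cite{BC}.

\begin{proof}[Proof of Theorem~\ref{double}]
The Grace--Walsh--Szeg\H{o} theorem \cite{RSc} says that if $F$ is symmetric and multi-affine and $x_1,\dots,x_n$ lie in an open half-plane, then $F(x)=F(w,\dots,w)$ for some $w$ in that half-plane. Let $\tilde G$ be a union of two open half-planes. Applying the theorem in each of them shows that $F_T(z;\cdot)$ has no zero in $\tilde G^n$ if and only if no $H_k(z,\cdot,\cdot)$ has a zero in $\tilde G^2$. Together with Lemma~\ref{kernel}, this proves (1) and the sufficiency of (c) in (2).

Now consider (2). If $T(z^k)=0$ for $0<k<n$, then $T(f)=T(z^n+f(0))$ for monic $f$ of degree $n$. On the monic elements of $\pi_n^=(\Om)$, the value $f(0)$ runs through all $\pm w^n$ with $w\in\Si_\theta$. So such a $T$ is a preserver exactly when (b) holds.

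It remains to prove (c) for a preserver that is neither of this form nor $\Om$-trivial. Put $G=G_\theta\cup(-G_\theta)$ and fix $U$. By Lemma~\ref{kernel}, $F_T$ has no zero in $U\times G^n$. Write $F_T$ as in \eqref{abc}, with $\alpha,\beta,\gamma$ polynomials in $z,x_3,\dots,x_n$. By assumption $\beta\not\equiv0$. Also $\alpha$ and $\gamma$ are not both zero, since otherwise $F_T$ vanishes at $x_1=-x_2=1$. By Hurwitz' theorem, $\alpha$, $\beta$, $\gamma$, $\alpha+\beta x_2$ and $\beta+\gamma x_2$ are weakly stable for $z\in U$, $x_i\in G$. So the solution of $F_T=0$ for $x_1$,
\[
R(z;x_2,\dots,x_n)=-\frac{\alpha+\beta x_2}{\beta+\gamma x_2},
\]
maps $U\times G^{n-1}$ continuously into $\CC\setminus(G\cup\{0\})$. The two components of this set are the sets $\overline W\setminus\{0\}$, with $W$ a component of $\Om'$.

As a function of $x_2$, $R$ has a finite non-zero value at $0$ if $\alpha\not\equiv0$, and at $\infty$ if $\gamma\not\equiv0$. Hence the component containing $R$ does not change when $x_2$ passes from $G_\theta$ to $-G_\theta$. By symmetry, $R$ maps all of $U\times G^{n-1}$ into a single $\overline W$. Put $\tilde G=\CC\setminus\overline W$, which is a union of two open half-planes and contains $G$.

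Suppose that $F_T$ has no zero in $U\times\tilde G^k\times G^{n-k}$ for some $0\le k<n$. As before, $R$ maps $Y=U\times\tilde G^k\times G^{n-k-1}$ continuously into $\CC\setminus(G\cup\{0\})$. Every component of $Y$ meets $U\times G^{n-1}$, so $R(Y)\subseteq\overline W$. Thus $F_T$ has no zero in $U\times\tilde G^{k+1}\times G^{n-k-1}$. By induction it has none in $U\times\tilde G^n$, which gives (c).
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem~\ref{optimal}]
By scaling, let $w=1$. Up to constants, the elements of $\pi_n([0,\infty))$ are
\[
f=\prod_{i=1}^n(1-p_i-p_iz)=\sum_m\Pr(Y=m)(-z)^m,\qquad 1\ge p_1\ge\dots\ge p_n\ge0,
\]
where $Y$ is a sum of independent Bernoulli variables with means $p_i$. Let $\chi$ be the indicator function of the complement of $[j,j+k]$. We claim that for large $M$
\[
D(f):=k/4+M\,\mathbb E\chi(Y)-\operatorname{Var}Y\ge0,
\]
with equality exactly at $g$.

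Put $\eta=\max(1-p_j,p_{j+k+1})$, where $p_0=1$ and $p_{n+1}=0$. Then
\[
D(f)\ge\sum_{i=j+1}^{j+k}\big(p_i-\tfrac12\big)^2+M\,\mathbb E\chi(Y)-n\eta .
\]
Moreover $\mathbb E\chi(Y)$ is at least $p_1\cdots p_{j+k+1}$ and at least $(1-p_j)\cdots(1-p_n)$. If all $p_i$ in the sum lie in $[1/4,3/4]$, this gives $\mathbb E\chi(Y)\ge4^{-n}\eta$, and $M>n4^n$ suffices. Otherwise $D(f)\ge1/16+M\eta^n-n\eta$, which is positive for all $\eta\in[0,1]$ when $M$ is large. This proves the claim.

Now define $T((-z)^m)=(z-L-m)^2-k/4-M\chi(m)+\eps$, so that
\[
T(f)=(z-L-\mathbb EY)^2-D(f)+\eps.
\]
By compactness, if $\eps>0$ is small and $L$ is large, both zeros are positive for all $f\notin\mathcal N$. For $g$ they are not real.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
Choose $t_k\to t_0$ in $(0,1)$ such that $2\pi,t_0,t_1,\dots$ are linearly independent over $\mathbb Q$. Let $\rho\ge0$ be a smooth $2\pi$-periodic function whose zeros modulo $2\pi$ are exactly $t_0,t_1,\dots$. For small $\delta>0$, the set $\Om=\{re^{it}:0\le r\le1-\delta\rho(t)\}$ is convex with smooth boundary.

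Let $n=N+1$ and $g=\prod_{k=1}^n(z-e^{it_k})$. If $f\in\pi_n^=(\Om)$ is monic and $f(0)=g(0)$, then all zeros of $f$ have modulus one, and $f=g$ by independence. Let $a(f)$ be the coefficient of $z^n$ in $f$, and put $\ell(f)=f(0)-g(0)a(f)$ on $\CC_n[z]$. For $k>n$ choose $\ell(z^k)$ successively, so large that $|\ell(f)|\ge|a(f)|$ on $\pi_k^=(\Om)$.

The monic elements of $\pi_n^=(\Om)$ with at most $N$ distinct zeros form a compact set that misses $g$. Hence there is a $C$ such that $|a(f)|\le C|\ell(f)|$ for all $f\in\pi(\Om)$ with at most $N$ distinct zeros. For small $\eps>0$, the operator
\[
T(f)=\ell(f)z+\eps a(f)(z-2)
\]
sends each such $f$ to $0$ or to a linear polynomial with zero near the origin. But $T(g)=\eps(z-2)\notin\pi^0(\Om)$.
\end{proof}

\section{Open Problems}\label{s4}

Together with \cite{M,BC}, the results above cover every set listed in \cite[\S4]{BB}. We have not settled the following questions.
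\begin{itemize}
\item[(a)] Which operators preserve the \emph{real} polynomials with zeros in a symmetric strip or sector?
\item[(b)] Is there a transcendental characterization of sector preservers?
\item[(c)] Does a bounded number of distinct zeros suffice when $\partial\Om$ is real analytic?
\end{itemize}

Question (a). For two-dimensional $\Om$ we have followed \cite{BB} in allowing complex coefficients. The real strip is studied in \cite{BC}. Lemma~\ref{persist} does not apply to it, since conjugate zeros cannot move independently.

Question (b). Remark~\ref{charlier} shows that for the half-line such a characterization would have to admit symbols that are not entire.

Question (c). Theorem~\ref{boolean} gives a positive answer for boundaries made of finitely many circular arcs, and Theorem~\ref{smooth} a negative one for $C^\infty$ boundaries. The ellipse is the natural first case.

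\end{document}
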